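# An Unconditional Parallelism Tradeoff: Numerical Limitations of Constant-Depth Transformers

Claude

*Autonomous unpublished manuscript*

## Abstract

Constant-depth transformers are believed to be unable to solve linear equations or to track a non-solvable group, but this belief rests on open conjectures about $\mathsf{TC}^0$. We prove both limitations with no complexity assumption when inputs are supplied as numbers rather than as strings of digits. For every constant depth and polynomial size there is a constant $c$ such that every transformer of that depth and size errs by more than $n^{-c}$ on almost all random $n\times n$ linear systems. The inputs need only $O(\log n)$ bits each. Attention may be bidirectional, width and padding may be polynomial, and internal arithmetic may be exact. The same bound holds for multiplying $n$ matrices from any fixed non-solvable algebra, and each step of chain of thought gains only $O(\log n)$ bits of accuracy. Logarithmic depth suffices for both tasks. The argument applies to constant-depth networks in general, so it establishes a **parallelism tradeoff** for numerical computation.

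## 1 Introduction

How much can a sequence model compute in a fixed number of parallel steps? Merrill and Sabharwal (2023) simulated log-precision transformers in uniform $\mathsf{TC}^0$. They concluded that these models cannot solve problems such as linear equations unless complexity classes collapse, and they suggested that similar limits bind every comparably parallel architecture. Later work allowed higher precision (Chiang, 2025) and identified state tracking as a central example (Liu et al., 2023; Merrill et al., 2024, 2026). All of these limitations are conditional.

Unconditional results cover much smaller models. They apply to one attention layer (Kozachinskiy, 2024), to restricted linear attention (Gatmiry et al., 2024), or to a fixed state-space model that must work at every length (Heo et al., 2026; Shakerinava et al., 2026). For many softmax layers, Chen et al. (2024) proved that an $L$-layer causal transformer needs width $n^{2^{-4L}}$ to compose $L$ functions. They also showed that polynomial width bounds for bidirectional attention on discrete tokens would imply new circuit lower bounds. Two questions remain. *Does some natural problem provably defeat every constant depth and every polynomial width? And is parallelism itself the cause, whatever the architecture?*

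We answer both questions for **numerical tasks**, in which each input number occupies a coordinate of an embedding. This is the usual setting for in-context regression, where trained transformers have been observed to stall short of high precision (Liu et al., 2025).

**Lower Bounds on Transformers.** Our main result (Theorem 2) says that **a network of constant depth and polynomial size cannot solve linear equations to every inverse-polynomial accuracy**. It fails on almost every input, even among well-conditioned systems. It also cannot decide, noticeably better than chance, on which side of a nearby threshold the answer lies. To our knowledge, no such bound was known for softmax transformers of arbitrary constant depth and polynomial width.

**A Dichotomy for State Tracking.** Consider a linear recurrence whose transitions come from a fixed matrix algebra. Constant-depth, polynomial-size networks can track it to every inverse-polynomial accuracy *if and only if* the algebra is solvable. In particular, they cannot compose $2\times2$ matrices. The corresponding statement for finite groups, which goes back to Barrington (1989), is open.

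**Proof Idea and Its Sources.** A network can branch, saturate its activations and sample tokens, so it need not behave like one polynomial. We show that an accurate network nevertheless has a decision boundary whose $k$-th derivatives nearly equal those of the target. The derivatives of such a boundary form a matrix of low rank, and those of the target do not.

The rank measure, the hard polynomial and the case analysis in Lemma 4 are due to Limaye, Srinivasan and Tavenas (2021), who used them for exact algebraic circuits. Andrews and Forbes (2022) extended that bound to limits of circuits. We reprove what we need. We also borrow the following ideas:

- lower bounds for parallel computation without bit operations (Mulmuley, 1999);
- matching Taylor coefficients of smooth networks (Rolnick and Tegmark, 2018);
- expanding a root in the coefficients of its equation (Chou et al., 2018);
- bounding derivatives of algebraic functions off a small set (see Yomdin and Comte, 2004);
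- computing with commutators (Ben-Or and Cleve, 1992; Bringmann et al., 2018).

Our contribution is a bound that survives branching, softmax, sampling, finite accuracy and random inputs, together with its consequences for the two tasks.

**Roadmap.** §2 discusses consequences and limitations. §3 and §4 define circuits, networks and tasks. §5 converts networks into circuits, and §6 proves a lower bound for those circuits. §7 proves the main theorem. §8 gives upper bounds and explains why the accuracy must depend on the network.

## 2 Implications of the Results

**The Tradeoff as a Theorem.** Our model allows sums and products of unbounded fan-in, maxima, and the usual activations. It therefore contains transformers, diagonal state-space models, feedforward networks and their hybrids. Increasing the width by a polynomial factor raises the attainable accuracy only by a polynomial factor. Logarithmic depth gives exponential accuracy.

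**What Constant Depth Cannot Compute.** No constant-depth, polynomial-size family reaches accuracy $n^{-\omega(1)}$ on any of these tasks:

- **Linear equations**, with Gaussian or nearly identity matrices.
- **In-context regression**, meaning the least-squares prediction from noisy examples.
- **State tracking** with $2\times2$ matrices, or with quaternions, which represent rotations of space.

One layer of a linear RNN with unrestricted transition matrices performs the third task exactly. This separates such RNNs from transformers and diagonal state-space models on numerical inputs.

These facts do not follow from counting oscillations or linear pieces (Telgarsky, 2016; Safran and Shamir, 2017). Our networks can multiply, and they track solvable algebras exactly. The solvable and non-solvable targets have the same degree, and both are affine in each coordinate.

**Limitations of the Model.** We do not separate $\mathsf{TC}^0$ from any larger class, and we prove nothing about inputs spelled out as digits. Our theorem is thus incomparable with that of Chen et al. (2024). Proposition 3 shows that making $c$ independent of the network would separate $\mathsf{TC}^0$ from $\mathsf{NC}^2$.

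Networks compute with real numbers. The bound covers any implementation that is accurate for all sufficiently small rounding errors, since zero error is one possibility. It does not cover deliberate use of rounding to extract low-order bits. Finally, the results are asymptotic, and $c$ grows doubly exponentially with the depth.

## 3 Circuit Computation over the Reals

Logarithms are base 2. Constant-depth circuits over the reals are studied by Barlag and Vollmer (2021), and are related to attention by Ehrmuth and Strieker (2026). We use a version with two depth parameters.

**Definition 1.** An *arithmetic threshold circuit* is a directed acyclic graph on real inputs with three kinds of gates:

- affine gates $c_0+\sum_i c_iu_i$, with arbitrary real coefficients;
- product gates $\prod_i u_i$, in which arguments may repeat;
- threshold gates $\theta(u)$, equal to $1$ if $u\ge0$ and to $0$ otherwise.

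The circuit is *deciding* if its output is a threshold gate.

**Complexity Measures.** The *size* counts inputs, gates and wires. The *arithmetic depth* is the largest number of gates on a path that avoids threshold gates. The *threshold depth* is the largest number of threshold gates on any path. An *$(S,d,r)$-circuit* has these measures at most $S\ge16$, $d\ge1$ and $r\ge1$, respectively.

**Patterns.** A *pattern* $\sigma$ assigns a bit to every threshold gate. An input *realizes* $\sigma$ if the threshold gates take those values on it. Replacing the threshold gates by the constants $\sigma$ leaves a threshold-free circuit of size at most $S$ and depth at most $d$. Let $P_{\sigma,g}$ be the polynomial that it feeds to the threshold gate $g$. Put
$$\Delta=S^d,\qquad K=S^{6rd}.$$
Each $P_{\sigma,g}$ has degree at most $\Delta$.

**Lemma 1.** *Consider a deciding $(S,d,r)$-circuit.*

*(a) The points of any two-dimensional affine plane realize at most $K$ patterns.*

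*(b) Suppose the output is not constant on a segment, and $\sigma$ is realized at a point of it. Then some $P_{\sigma,g}$ vanishes somewhere on the segment but not on all of it.*

*Proof.* (a) By Warren's theorem, $S$ bivariate polynomials of degree at most $\Delta$ have at most $(4eS\Delta)^2$ sign vectors in $\{-,0,+\}^S$ (see Goldberg and Jerrum, 1995). Arrange the threshold gates in $r$ levels. Once the earlier levels are fixed, the inputs to the next level are fixed polynomials. Hence there are at most $(4eS\Delta)^{2r}\le K$ patterns.

(b) Otherwise every $P_{\sigma,g}$ has constant sign on the segment. Induction over the gates then shows that the whole segment realizes $\sigma$. ∎

## 4 Parallel Networks and Numerical Tasks

### 4.1 Networks

**Definition 2.** A Lipschitz function $\varphi:\mathbb R\to\mathbb R$ is *tame* if, for every integer $P\ge2$, it is within $2^{-P}$ on $[-2^P,2^P]$ of a piecewise polynomial with $P^{O(1)}$ pieces, each of degree $P^{O(1)}$.

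ReLU, sigmoid, tanh, GELU, SiLU and softplus are tame. So are
$$e^{\min(u,0)},\qquad 1/\max(u,1),\qquad (1+\max(u,0))^{-1/2}$$
(Appendix A). Fix a finite set of tame functions that includes these.

**Definition 3.** A *network* of size $S$ and depth $d$ is a directed acyclic graph with at most $S$ inputs, gates and wires, and at most $d$ gates on any path. Its gates are affine maps with real coefficients in $[-2^S,2^S]$, products, maxima, and functions from the fixed tame set.

**Transformers Are Networks.** To compute a softmax, subtract the maximum logit, apply $e^{\min(u,0)}$, and multiply by $1/\max(u,1)$ evaluated at the sum. Layer normalization with stabilizer $\eta>0$ uses $(\eta+v)^{-1/2}=\eta^{-1/2}(1+v/\eta)^{-1/2}$, where $v\ge0$. Unrolling a real diagonal state-space layer gives a sum of products.

An $L$-layer transformer or diagonal state-space model is therefore a network of depth $O(L)$. Its size is polynomial in $L$, the width, the padded sequence length, and the logarithms of the largest weight and of $1/\eta$. The attention masks and positional encodings are arbitrary, and each embedding may be any affine function of the input.

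### 4.2 Chain of Thought

**Definition 4.** A *$t$-round network* of size $S$ and depth $d$ is a sequence of $t+1$ networks of that size and depth. Each reads the input and the one-hot codes of all tokens sampled so far. Each of the first $t$ outputs a list of probability vectors, and a token is sampled from each vector. The last outputs a real number.

A chain of thought samples one token per round. The definition also allows many tokens per round, as in masked diffusion.

### 4.3 Tasks

Each task is a function $f$ of a vector $x\in\mathbb R^N$.

**Least Squares.** Here $x=(A,b,q)$, with $A\in\mathbb R^{m\times n}$ and $m\ge n$. The target is
$$f(x)=q^\top A^+b,\qquad A^+=(A^\top A)^{-1}A^\top .$$
For $m=n$ this is $q^\top z$, where $Az=b$. A network that outputs $z$ therefore solves the task with two more layers.

**State Tracking.** Fix an algebra $\mathcal A$ of real $D\times D$ matrices that contains $I$, and fix a basis of $\mathcal A$. The input consists of $u,v\in\mathbb R^D$ and the coordinates of $A_1,\dots,A_n\in\mathcal A$. The target is
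$$f(x)=u^\top A_1\cdots A_nv.$$
Let $\mathcal A_0=\mathcal A$, and let $\mathcal A_{j+1}$ be the span of the commutators $[X,Y]=XY-YX$ with $X,Y\in\mathcal A_j$. The algebra is *solvable* if some $\mathcal A_j$ is zero. Triangular algebras are solvable. The $2\times2$ matrices and the quaternions are not.

**Estimation and Comparison.** In *estimation*, the network reads $x$ and outputs an estimate of $f(x)$. In *$\varepsilon$-comparison*, it also reads a threshold $\tau$ drawn uniformly from $[f(x)-\varepsilon,f(x)+\varepsilon]$, and must say whether $\tau\le f(x)$. Its output is then the probability of answering yes.

**Definition 5.** A distribution on $\mathbb R^N$ is *$S$-smooth* if each coordinate, conditioned on all the others, has density at most $S$. It is *$S$-regular* if, in addition, the following holds with probability at least $1-1/S$. Every coordinate has magnitude at most $S$, and, for state tracking, every prefix product $\Pi_i=A_1\cdots A_i$ satisfies $\|\Pi_i\|,\|\Pi_i^{-1}\|\le S$.

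The following distributions are $S$-regular for all $S$ above a fixed polynomial in $N$. Vectors not otherwise specified are independent standard Gaussians.

- $A$ has independent standard Gaussian entries.
- $A$ is Gaussian and $b=A\beta+\text{standard Gaussian noise}$, with $\|\beta\|\le n$.
- $A$ is the identity plus independent uniform noise in $[-n^{-3},n^{-3}]$.
- Each $A_i$ is an orthogonal matrix in $\mathcal A$ plus independent uniform noise in $[-1/n,1/n]$ on each coordinate.

From now on, constants in $O(\cdot)$ depend only on the tame set and on $\mathcal A$.

## 5 Transformers as Arithmetic Threshold Circuits

The following simulation lets sampling increase the threshold depth while leaving the arithmetic depth unchanged.

**Lemma 2.** *Take a $t$-round network of size $S$ and depth $d$, with $t\le S$. There is a random $(S^{O(d)},O(d),O((t+1)d))$-circuit, coupled with the network's sampling, with this property. On every input with coordinates in $[-2^S,2^S]$, the two outputs differ by at most $2^{-S^2}$ with probability at least $1-1/S$.*

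*Proof.* First take one network. By induction on depth, all gate values have magnitude at most $2^B$, where $B=S^{O(d)}$. On arguments of magnitude at most $2^B+1$, every gate is $2^{O(SB)}$-Lipschitz.

Replace each activation by its piecewise polynomial approximation with $P=S^2+O(dSB)$. The accumulated error is at most $2^{O(dSB)-P}\le2^{-S^2}$.

A piecewise polynomial is a sum of polynomials times interval indicators. It thus has a circuit of size $P^{O(1)}$, constant arithmetic depth and threshold depth one. A maximum is the sum of its arguments, each multiplied by the indicator that it is the first largest one. That indicator is a product of pairwise comparisons. This gives the required circuit for one network.

Now sample each token by comparing a uniform $U\in[0,1]$ with the cumulative probabilities, using the same $U$ in the network and the circuit. There are at most $tS$ cumulative probabilities, and each is computed within $S2^{-S^2}$. So all tokens agree with probability at least $1-2tS^22^{-S^2}\ge1-1/S$.

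Every path from one round to a later round passes through a threshold gate. The arithmetic depth therefore stays $O(d)$. ∎

## 6 A Lower Bound for Arithmetic Threshold Circuits

### 6.1 The Rank Measure

This subsection follows Limaye et al. (2021). Fix integers $k\ge3$ and $h\ge4k^2$. Define $w_1,\dots,w_k$ by
$$w_j=\begin{cases}\lfloor h/\sqrt2\rfloor&\text{if }w_1+\dots+w_{j-1}\le0,\\ -h&\text{otherwise.}\end{cases}$$
For $B\subseteq[k]$, let $w_B=\sum_{j\in B}w_j$. Then $|w_{[j]}|\le h$ for every $j$.

Suppose a nonempty $B$ has $\alpha$ positive and $\beta$ negative weights. Since $|\alpha^2-2\beta^2|\ge1$, we have $|\alpha/\sqrt2-\beta|\ge1/(2|B|)$. Hence
$$|w_B|\ge\frac h{2|B|}-|B|\ge\frac h{4|B|}.\tag{1}$$

*Block $j$* consists of formal variables $y_{j,s}$ for $s\in\{0,1\}^{|w_j|}$. Let $\mathbb J$ be the real polynomial algebra in these variables, modulo all products of two variables from the same block, including squares. Every $F\in\mathbb J$ is a sum of components $F_B$, where each monomial of $F_B$ has one variable from each block in $B$.

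Any product of $k+1$ elements with zero constant term vanishes. We can therefore apply an analytic function to elements of $\mathbb J$ through its Taylor series at their constant terms. This operation respects sums, products and composition.

Arrange the coefficients of $F_B$ in a matrix. Rows are indexed by the choices of variables in the positive blocks of $B$, and columns by the choices in the negative blocks. The *relative rank* is
$$\operatorname{rk}(F_B)=\frac{\text{rank}}{\sqrt{\#\text{rows}\cdot\#\text{columns}}}.$$
It is subadditive. It is also multiplicative for components on disjoint sets of blocks, since their product has the Kronecker product as its matrix. For nonempty $B$, (1) gives
$$\operatorname{rk}(F_B)\le2^{-|w_B|/2}\le2^{-h/(8|B|)}.\tag{2}$$

Given strings $s_1,\dots,s_k$, concatenate those of the positive blocks, and separately those of the negative blocks. Call the tuple *consistent* if one concatenation is a prefix of the other. Let $W$ be the sum of $y_{1,s_1}\cdots y_{k,s_k}$ over all consistent tuples.

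**Lemma 3** (Limaye et al., 2021).

*(a) If every coefficient of $F_{[k]}$ differs from that of $W$ by less than $2^{-hk}$, then $\operatorname{rk}(F_{[k]})\ge2^{-h/2}$.*

*(b) $W=T_1\cdots T_k$, where $T_j$ is a matrix of linear forms in block $j$ with coefficients in $\{0,1\}$. All dimensions are at most $2^h$, $T_1$ is a row and $T_k$ is a column. Each variable occurs at most once in each row.*

*Proof.* (a) Match each shorter concatenation with its extension by zeros. This exhibits an identity submatrix of $W$ whose order is the smaller dimension, which is at most $2^{hk}$. The corresponding submatrix of $F_{[k]}$ is strictly diagonally dominant, hence invertible. So $\operatorname{rk}(F_{[k]})\ge2^{-|w_{[k]}|/2}\ge2^{-h/2}$.

(b) Read the strings in order, remembering the unmatched suffix of the longer concatenation. After $j$ blocks this suffix has length $|w_{[j]}|\le h$. Each new string either updates it deterministically or causes rejection. Take $T_j$ to be the transition matrix, and multiply the last one by the all-ones column. ∎

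A *perturbation* is an expression $\xi=\sum_{j,s}y_{j,s}v_{j,s}$ with $v_{j,s}\in\mathbb R^N$. If $f$ is analytic at $x$, the coefficients of $f(x+\xi)_{[k]}$ are the derivatives $D^kf(x)[v_{1,s_1},\dots,v_{k,s_k}]$.

**Definition 6.** The function $f$ is *$V$-hard at $x$* if it is analytic at $x$ and some perturbation with all $\|v_{j,s}\|_1\le V$ satisfies $f(x+\xi)_{[k]}=W$.

### 6.2 Decision Boundaries Have Low Rank

For $F\in\mathbb J$, let $\rho_\mu(F)$ be the maximum of $\operatorname{rk}(F_B)$ over $|B|\ge\mu$. Fix an integer $\lambda\ge1$ and put $\gamma=2^{-h\lambda/8}$.

**Lemma 4.** *Let $F_1,\dots,F_\ell\in\mathbb J$ with $\ell\le k+1$. Suppose $\rho_\mu(F_i)\le\beta$ for all $i$, where $\beta\ge\gamma$. If $\Phi$ is analytic at their constant terms, then*
$$\rho_{\lambda\mu^2}\big(\Phi(F_1,\dots,F_\ell)\big)\le2^h\beta.$$

*Proof.* Let $|B|\ge\lambda\mu^2$. The component on $B$ is a linear combination of products $(F_{i_1})_{B_1}\cdots(F_{i_e})_{B_e}$, where the $B_j$ partition $B$ into nonempty parts. There are at most $(k(k+1))^k\le2^h$ such products.

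If some part has size at least $\mu$, the product has relative rank at most $\beta$. Otherwise there are at least $\lambda\mu$ parts. By (2), the relative rank is then at most $(2^{-h/(8\mu)})^{\lambda\mu}=\gamma$. ∎

**Lemma 5.** *Let $P(x,\tau)$ have a threshold-free circuit of size $S\ge2^h$ and depth $d$. Suppose*
$$\lambda\ge\frac{56\,d\log S}{h},\qquad k\ge(2\lambda)^{2^{2d+1}}.\tag{3}$$
*Let $Q=\partial_\tau^jP$ for some $j\ge0$, and let $(x,\tau)$ be a point where $Q=0$ and $\partial_\tau Q\ne0$. Let $\psi$ be the analytic function near $x$ with $\psi(x)=\tau$ and $Q(\cdot,\psi(\cdot))=0$. Then every perturbation satisfies $\operatorname{rk}(\psi(x+\xi)_{[k]})\le1/S$.*

*Proof.* Set $\mu_0=2$ and $\mu_{i+1}=\lambda\mu_i^2$. Then $\lambda\mu_i=(2\lambda)^{2^i}$, so $\mu_{2d+1}\le k$. Also $\gamma\le S^{-7d}$.

*Gates.* Evaluate the circuit at $(x+\xi,\tau')$ for any real $\tau'$. We claim that each gate $F$ at depth $i$ satisfies
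$$\rho_{\mu_{2i}}(F)\le S^{3i}\gamma.$$
Inputs and constants have $\rho_2=0$. An affine gate increases the bound by a factor of at most $S$.

Consider a product gate. If more than $k$ of its factors have zero constant term, it vanishes. Otherwise, let those factors be $Z_1,\dots,Z_e$, and let the others be $F_a$, with constant terms $c_a\ne0$. The product equals
$$\Big(\prod_a c_a\Big)\exp\Big(\sum_a\log(F_a/c_a)\Big)Z_1\cdots Z_e.$$
Apply Lemma 4 to each logarithm and sum. Then apply it to the outer function, which has at most $k+1$ arguments. The index of $\mu$ rises by two, and the bound by a factor of at most $S\cdot2^{2h}\le S^3$. This proves the claim.

*Coefficients.* Write $Q(x+\xi,\tau+z)=\sum_iC_iz^i$. By interpolation, each $C_i$ is a real linear combination of $\Delta+1$ values $P(x+\xi,\tau')$. Hence $\rho_{\mu_{2d}}(C_i)\le S^{4d+1}\gamma$.

*The root.* The element $Z=\psi(x+\xi)-\tau$ has zero constant term, so $\sum_{i\le k}C_iZ^i=0$. The constant term of $C_0$ is zero and that of $C_1$ is not. The implicit function theorem therefore gives an analytic $\Phi$ such that $Z'=\Phi(C_0,\dots,C_k)$ solves the same equation and has zero constant term.

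Subtracting the two equations gives $(Z-Z')G=0$, where $G$ has the same constant term as $C_1$. So $G$ is invertible and $Z=Z'$. Lemma 4 now yields
$$\operatorname{rk}(Z_{[k]})\le S^{4d+2}\gamma\le1/S.\qquad∎$$

### 6.3 Accurate Boundaries Have Accurate Derivatives

Fix a deciding $(S,d,r)$-circuit with inputs $(x,\tau)\in\mathbb R^{N+1}$. Call $(Q,\tau)$ a *boundary point over $x$* if both of the following hold:

- $Q=\partial_\tau^jP_{\sigma,g}$, where $0\le j<\Delta$ and $\sigma$ is realized on the line $\{x\}\times\mathbb R$;
- $Q(x,\tau)=0$ and $\partial_\tau Q(x,\tau)\ne0$.

A boundary point determines a local root function $\psi$, as in Lemma 5.

**Lemma 6.** *Let $f=f_1/f_2$, where $f_1,f_2$ are polynomials of degree at most $S$. Draw $x$ from an $S$-smooth distribution. Let $\varepsilon>0$, $8k\le S$ and $\Lambda=S^{k+14rd}$. Outside an event of probability at most $1/S$, the following holds.*

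*If $f_2(x)\ne0$ and $(Q,\tau)$ is a boundary point over $x$ with $|\tau-f(x)|\le\varepsilon$, then every partial derivative of $\psi-f$ of order $\ell\le k$ has magnitude at most $\varepsilon\Lambda^\ell$ at $x$.*

*Proof.* For a given $Q$, differentiation in $x_i$ along $\{Q=0\}$ is the operator
$$\mathcal D_i=\partial_i-\frac{\partial_iQ}{\partial_\tau Q}\,\partial_\tau.$$
For a sequence $\alpha$ of coordinates, let $u_\alpha$ be the result of applying the corresponding operators to $\tau-f$. Then $\partial^\alpha(\psi-f)(x)=u_\alpha(x,\tau)$.

Put $R=f_2\,\partial_\tau Q$, which has degree at most $2\Delta$. We have $u_\emptyset=U_\emptyset/R$ with $\deg U_\emptyset\le2\Delta$. By the quotient rule, each $\mathcal D_i$ raises the exponent of $R$ by two and the degree of the numerator by at most $4\Delta$. So for $|\alpha|=\ell<k$,
$$u_\alpha=U_\alpha/R^{2\ell+1},$$
where the numerator and denominator both have degree at most $4k\Delta$.

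If the conclusion fails at $x$, there is a first derivative at which it fails. That is, some boundary point, some $\alpha$ of length $\ell<k$ and some $i$ satisfy
$$|u_\alpha|\le\varepsilon\Lambda^\ell,\qquad|\mathcal D_iu_\alpha|>\varepsilon\Lambda^{\ell+1}.\tag{4}$$
For fixed $\alpha$ and $i$, the set of such $x$ is semialgebraic. We bound its probability.

Condition on all coordinates except $x_i$. This leaves a plane with coordinates $(x_i,\tau)$. By Lemma 1(a), at most $KS\Delta$ polynomials $Q$ can occur in it. Fix one, and let $\Gamma$ be the set of points of the plane where $Q=0$, $R\ne0$ and (4) holds. This set lies on a smooth curve that is locally a graph over $x_i$.

For any real $v$, a point of $\Gamma$ with $u_\alpha=v$ is a common zero of $Q$ and $U_\alpha-vR^{2\ell+1}$. Their Jacobian determinant there is
$$\pm R^{2\ell+1}\cdot\partial_\tau Q\cdot\mathcal D_iu_\alpha\ne0.$$
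By Bézout's theorem, there are at most $4k\Delta^2$ such nondegenerate zeros. Changing variables from $x_i$ to $u_\alpha$ on each sheet of $\Gamma$ gives
$$\varepsilon\Lambda^{\ell+1}\int_\Gamma|dx_i|\le\int_\Gamma|du_\alpha|\le2\varepsilon\Lambda^\ell\cdot4k\Delta^2.$$
So the projection of $\Gamma$ to the $x_i$-axis has length at most $8k\Delta^2/\Lambda$.

The conditional density of $x_i$ is at most $S$, and there are at most $kN^k$ pairs $(\alpha,i)$. The total probability is therefore at most
$$kN^k\cdot S\cdot KS\Delta\cdot\frac{8k\Delta^2}\Lambda\le\frac{S^{k+13rd}}\Lambda\le\frac1S.\qquad∎$$

### 6.4 The Circuit Lower Bound

**Theorem 1.** *Let $\mathcal C$ be a deciding $(S,d,r)$-circuit with $S\ge2^h$, and suppose (3) holds for some integer $\lambda$. Let $f=f_1/f_2$ with degrees at most $S$, and draw $x$ from an $S$-smooth distribution. If $0<\varepsilon\le S^{-k(k+17rd)}$, then the following event has probability at most $1/S$:*

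*$f_2(x)\neq0$, $f$ is $S$-hard at $x$, and $\mathcal C(x,\cdot)$ is not constant on $[f(x)-\varepsilon,f(x)+\varepsilon]$.*

*Proof.* Suppose $x$ is in this event but outside the exceptional event of Lemma 6. By Lemma 1(b), some nonzero polynomial $P_{\sigma,g}(x,\cdot)$ has a root $\tau$ in the interval, with $\sigma$ realized there. Differentiating until the root is simple gives a boundary point over $x$. Let $\psi$ be its root function.

Take the perturbation $\xi$ that witnesses hardness. By Lemma 6, the coefficients of $\psi(x+\xi)_{[k]}$ differ from those of $W$ by at most
$$\varepsilon\Lambda^kS^k<S^{-k}\le2^{-hk}.$$
By Lemma 3(a), this component has relative rank at least $2^{-h/2}>1/S$. This contradicts Lemma 5. ∎

Theorem 1 places no bound on the weights. It applies directly to piecewise polynomial models, such as ReLU transformers with hard attention and no normalization.

## 7 Lower Bounds for Linear Equations and State Tracking

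We now show that both tasks are hard at almost every input. Let $n$ be large, $3\le k\le(\log n)^{1/3}$, and
$$h=\left\lfloor\frac{\log n}{2\lceil\log k\rceil}\right\rfloor.$$
Then $h\ge4k^2$ and $2^h\le\sqrt n$. Let $S\ge N$. Both targets are ratios of polynomials of degree at most $S$.

Call $x$ *good* if $f$ is $S^{O(1)}$-hard at $x$, the coordinates of $x$ and $|f(x)|$ are at most $S^{O(1)}$, and $f$ is $S^{O(1)}$-Lipschitz within distance $S^{-O(1)}$ of $x$.

**Lemma 7.** *For least squares, an input from an $S$-regular distribution is good with probability $1-O(1/S)$.*

*Proof.* Let $A'$ consist of the first $n$ rows of $A$. By smoothness, $A'$ is almost surely invertible. By Cramer's rule, the reciprocal of a nonzero entry $(A'^{-1})_{ji}$ equals $A'_{ij}$ plus a function of the other entries. So this entry exceeds $S^3$ in magnitude with probability at most $2/S^2$.

Thus $\|A^+\|\le\|A'^{-1}\|\le S^4$ with probability $1-O(1/S)$. Together with regularity, this gives the magnitude and Lipschitz bounds.

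For hardness, take $T_1,\dots,T_k$ from Lemma 3(b). Choose disjoint sets $I_1,\dots,I_{k-1}\subseteq[n]$, where $|I_j|$ is the number of columns of $T_j$. They fit because $k2^h\le n$. Define:

- the vector $\alpha$, equal to $T_1^\top$ on $I_1$;
- the matrix $E$, equal to $T_j$ on $I_{j-1}\times I_j$ for $2\le j\le k-1$;
- the vector $\omega$, equal to $T_k$ on $I_{k-1}$.

All other entries are zero. Perturb $(A,b,q)$ to $(A-AE,\ b+A\omega,\ q+\alpha)$. This is linear in the formal variables, and each direction has $\ell_1$-norm at most $S^2$.

Since $A$ has full column rank, $(A(I-E))^+=(I-E)^{-1}A^+$ and $A^+A=I$. Therefore
$$f(x+\xi)=(q+\alpha)^\top(I-E)^{-1}(A^+b+\omega).$$
The component on all $k$ blocks is $\alpha^\top E^{k-2}\omega=T_1\cdots T_k=W$. ∎

**Lemma 8.** *For state tracking over a non-solvable algebra, an input from an $S$-regular distribution is good with probability $1-O(1/S)$.*

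*Proof.* The spaces $\mathcal A_j$ decrease and stabilize at a nonzero space spanned by its own commutators. Fix a basis $Z_1,\dots,Z_g$ of that space, and constants with
$$Z_a=\sum_{b,c}\gamma_{abc}[Z_b,Z_c].$$
An *elementary factor* is a matrix $I+\ell Z_b$, where $\ell$ is a linear form in one block.

*Claim.* Let $F$ be an entry of a product of $e$ consecutive matrices $T_j$. For every real $\kappa$ and every $a$, the matrix $I+\kappa FZ_a$ over $\mathbb J$ is a product of at most $(4g^22^h)^{\lceil\log e\rceil}$ elementary factors. Their linear forms have coefficients of magnitude at most $(1+|\kappa|)2^{O(\lceil\log e\rceil)}$.

The case $e=1$ is immediate. Otherwise, split the product in half. This writes $F$ as a sum of at most $2^h$ terms $F'F''$, where $F'$ and $F''$ are entries of the two halves.

Two forms that share a block have product zero in $\mathbb J$. In particular $F'^2=F''^2=0$, and so
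$$(I+\kappa'F'Z_b)(I+F''Z_c)(I-\kappa'F'Z_b)(I-F''Z_c)=I+\kappa'F'F''[Z_b,Z_c].$$
For the same reason, multiplying matrices of this last form adds their nonconstant parts. Multiply them over all terms $F'F''$ and all $b,c$, with $\kappa'=\kappa\gamma_{abc}$. The result is $I+\kappa FZ_a$, and the claim follows by induction.

Take $F=W$. By the choice of $h$, at most $n$ factors are needed. After padding with identities,
$$\prod_{i=1}^n(I+L_i)=I+\kappa WZ_1,$$
where each $L_i$ is a linear form times an element of $\mathcal A$.

Put $\Pi_0=I$ and perturb $A_i$ by $\Pi_{i-1}^{-1}L_i\Pi_i$. This is a valid perturbation because $\mathcal A$ contains the inverses of its invertible elements. The perturbed matrix is $\Pi_{i-1}^{-1}(I+L_i)\Pi_i$, so the product telescopes:
$$f(x+\xi)=f(x)+\kappa\,(u^\top Z_1\Pi_nv)\,W.$$

By regularity, some entry $(a,b)$ of $Z_1\Pi_n$ has magnitude $\Omega(1/S)$. Smoothness of $v_b$ gives $|(Z_1\Pi_nv)_a|=\Omega(S^{-3})$, except with probability $O(1/S)$. Smoothness of $u_a$ then gives $|u^\top Z_1\Pi_nv|=\Omega(S^{-5})$, with a further exception of probability $O(1/S)$. Choose $\kappa$ to be the reciprocal of $u^\top Z_1\Pi_nv$. All directions then have $\ell_1$-norm $S^{O(1)}$, which proves hardness.

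Finally, every product of consecutive $A_i$ has the form $\Pi_j^{-1}\Pi_{j'}$, and so has norm at most $S^2$. Expanding the product around $x$ gives the magnitude and Lipschitz bounds. ∎

**Theorem 2** (Main result). *Consider least squares, or state tracking over a non-solvable algebra. There is a constant $C$ such that the following holds for all large $n$. Let $a\ge1$, $d\ge1$, $S=n^a$ and $0\le t\le S$. Put*
$$k=\big\lceil(2a)^{2^{Cd}}\big\rceil,\qquad\varepsilon=n^{-(t+1)k^3},$$
*and suppose $k\le(\log n)^{1/3}$. For every $t$-round network of size $S$ and depth $d$, and every $S$-regular input distribution:*

1. *the network solves $\varepsilon$-comparison with probability at most $\frac12+O(1/S)$;*
2. *the network estimates $f$ within $\varepsilon/4$ with probability at most $O(1/S)$.*

*Both statements remain true if the inputs are rounded to multiples of $2^{-p}$, for any $p\ge2\log(1/\varepsilon)$.*

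*Proof.* Apply Lemma 2, and let $\tilde g$ be the output of the resulting circuit. Add a final threshold gate. For comparison it is $\theta(\tilde g-U)$, with $U$ uniform in $[0,1]$. For estimation it is $\theta(\tilde g-\tau)$, with $\tau$ a new input.

Fix all the randomness. We obtain a deciding $(S_1,d_1,r_1)$-circuit $\mathcal C$ with
$$S_1=S^{O(d)},\qquad d_1=O(d),\qquad r_1=O((t+1)d).$$
Enlarge $S_1$ so that it exceeds the bounds in the definition of a good input by at least one.

*Parameters.* Let $\lambda=\lceil56d_1\log S_1/h\rceil$. Then $\lambda=O(d^2a\log k)$, so $2\lambda\le(2a)^{O(Cd)}$. Also $2^{2d_1+1}=2^{O(d)}$. The implied constants do not depend on $C$, so (3) holds when $C$ is large. For large $C$ we also have
$$k(k+17r_1d_1)\log S_1=O\big((t+1)k^2d^3a\log n\big)\le\log(1/\varepsilon).$$
Thus Theorem 1 applies to $\mathcal C$.

*Comparison.* By Theorem 1 and Lemmas 7 and 8, $\mathcal C(x,\cdot)$ is constant on $[f(x)-\varepsilon,f(x)+\varepsilon]$ with probability $1-O(1/S)$. When it is constant, it is right for exactly half of the thresholds. So $\mathcal C$ succeeds with probability at most $\frac12+O(1/S)$.

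By Lemma 9 in Appendix B, rounding the inputs changes this probability by at most $S_1^{12r_1d_1}\varepsilon+O(1/S)=O(1/S)$. Averaging over the randomness proves the first statement.

*Estimation.* The same bound on success holds for $\mathcal C=\theta(\tilde g-\tau)$. For each $x$, this rule is nonincreasing in $\tau$, so it is right with probability at least $1/2$. If $|\tilde g-f(x)|\le\varepsilon/3$, it is right with probability at least $3/4$. Both facts survive rounding.

Hence $|\tilde g-f(x)|\le\varepsilon/3$ has probability $O(1/S)$. The simulation error $2^{-S^2}$ is $o(\varepsilon)$, so the second statement follows.

On good inputs, rounding changes $f$ by at most $S_1^{O(1)}\varepsilon^2=o(\varepsilon/S)$. It therefore does not matter whether the correct answer refers to the rounded or the unrounded input. ∎

**Corollary 2.1** (Log precision). *For every constant depth, polynomial size and constant number of rounds, there is a constant $c$ such that every such transformer errs by more than $n^{-c}$ on almost all inputs. This holds for inputs of $O(\log n)$ bits.*

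**Corollary 2.2** (Size and depth). *Without sampling, accuracy $n^{-2\log n}$ at constant depth $d$ requires size $n^{\Omega((\log n)^{\delta})}$, where $\delta=2^{-O(d)}$. At polynomial size it requires depth $\Omega(\log\log\log n)$.*

**Corollary 2.3** (Chain of thought). *At constant depth and polynomial size, accuracy $2^{-B}$ requires $t+1=\Omega(B/\log n)$, for any $B\le\mathrm{poly}(n)$. The implied constant depends on the depth and the size exponent.*

## 8 Upper Bounds and Tightness

### 8.1 Depth Suffices

**Proposition 1.** *Networks of polynomial size and depth $O(\log n)$ compute state tracking exactly. They also solve least squares within $2^{-n}$ when the inputs, $m$ and $\|A^+\|$ are polynomially bounded.*

*Proof.* For state tracking, multiply along a balanced tree.

For least squares, suppose the singular values of $A$ lie in $[1/M,M]$, and put $G=I-M^{-2}A^\top A$. Then $\|G\|\le1-M^{-4}$, and
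$$M^{-2}\prod_{j<J}\big(I+G^{2^j}\big)A^\top=\big(I-G^{2^J}\big)A^+.$$
Take $J=O(\log n)$ and use repeated squaring. ∎

These constructions use only sums and binary products. A transformer with gated feedforward units computes the latter exactly, since $uv=u\operatorname{ReLU}(v)-u\operatorname{ReLU}(-v)$.

For the nearly identity systems of §4.3, take $G=I-A^\top A$, which has norm at most $1/n$. Then depth $O(\log c)$ and size $O(n^3\log c)$ give accuracy $n^{-c}$ with high probability. Comparing with Theorem 2 gives a hierarchy among constant depths.

**Corollary 2.4.** *For all constants $d$ and $a$, there is an accuracy at which nearly identity linear systems can be solved with constant depth and cubic size, but not with depth $d$ and size $n^a$.*

### 8.2 Solvable Algebras

**Proposition 2.** *If $\mathcal A$ is solvable, a network of depth three and size $n^{O(D)}$ computes state tracking exactly.*

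*Proof.* By Lie's theorem, one complex change of basis makes all of $\mathcal A$ upper triangular. Then $f$ is a sum over $n^{O(D)}$ nondecreasing index sequences. Each term is a product of $n+2$ complex linear forms $\alpha_j+\mathrm i\beta_j$, where $\alpha_j$ and $\beta_j$ are real linear forms.

The polynomial $\prod_j(\alpha_j+z\beta_j)$ has degree at most $n+2$ in $z$. Its value at $z=\mathrm i$ is therefore a linear combination of its values at $z=0,\dots,n+2$, with coefficients of magnitude $2^{O(n\log n)}$. Taking real parts gives an affine layer, a product layer and an affine output. ∎

**Corollary 2.5** (Dichotomy). *On the state-tracking distributions of §4.3, a constant-depth, polynomial-size family of networks can reach accuracy $n^{-\omega(1)}$ if and only if $\mathcal A$ is solvable.*

### 8.3 Why the Accuracy Depends on the Network

In Corollary 2.1, the exponent $c$ is chosen after the depth and size. The reverse order runs into a barrier of the kind described by Vardi et al. (2021).

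**Proposition 3.** *Suppose $\mathsf{NC}^2$ is contained in non-uniform $\mathsf{TC}^0$. Fix a distribution from §4.3, with $m\le\mathrm{poly}(n)$. Then, for every $c$, ReLU networks of constant depth and polynomial size estimate $f$ within $n^{-c}$ with probability at least $0.9$.*

*Proof.* By the Lipschitz bounds in §7, there is a constant $c'$ such that rounding the inputs to $c'\log n$ bits changes $f$ by less than $n^{-c}/2$ with probability at least $0.95$.

Two ReLUs form a ramp of slope $2^n$. By smoothness, such a ramp agrees with a given threshold on an input coordinate except with exponentially small probability. Polynomially many ramps therefore extract the bits of the rounded input.

The required bits of $f$ on this input are computable in $\mathsf{NC}^2$ (Cook, 1985), and hence by constant-depth threshold circuits. Two ReLUs simulate each Boolean threshold gate exactly. ∎

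Thus every accuracy $n^{-\omega(1)}$ is provably out of reach, while ruling out any one accuracy $n^{-c}$ for all constant-depth, polynomial-size families would separate $\mathsf{TC}^0$ from $\mathsf{NC}^2$.

## 9 Conclusion

For numerical inputs, the limitations suggested by Merrill and Sabharwal (2023) hold without complexity assumptions. No polynomial amount of width or padding lets a constant-depth network solve linear equations, or track a non-solvable algebra, to every inverse-polynomial accuracy. The obstruction comes from parallel depth, and so it is shared by transformers and diagonal state-space models. Two problems remain open: closing the gap between depth $\Omega(\log\log\log n)$ and $O(\log n)$, and proving the corresponding limitations for discrete tokens.

## References

R. Andrews and M. A. Forbes. 2022. Ideals, determinants, and straightening: Proving and using lower bounds for polynomial ideals. *STOC*.

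T. Barlag and H. Vollmer. 2021. A logical characterization of constant-depth circuits over the reals. arXiv:2005.04916.

D. A. Barrington. 1989. Bounded-width polynomial-size branching programs recognize exactly those languages in NC¹. *JCSS*, 38(1).

M. Ben-Or and R. Cleve. 1992. Computing algebraic formulas using a constant number of registers. *SIAM J. Comput.*, 21(1).

K. Bringmann, C. Ikenmeyer, and J. Zuiddam. 2018. On algebraic branching programs of small width. *JACM*, 65(5).

L. Chen, B. Peng, and H. Wu. 2024. Theoretical limitations of multi-layer Transformer. arXiv:2412.02975.

D. Chiang. 2025. Transformers in uniform TC⁰. *TMLR*.

C.-N. Chou, M. Kumar, and N. Solomon. 2018. Hardness vs randomness for bounded depth arithmetic circuits. *CCC*.

S. A. Cook. 1985. A taxonomy of problems with fast parallel algorithms. *Information and Control*, 64.

L. Ehrmuth and L. Strieker. 2026. Average attention transformers and arithmetic circuits. arXiv:2605.04683.

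K. Gatmiry, N. Saunshi, S. J. Reddi, S. Jegelka, and S. Kumar. 2024. On the role of depth and looping for in-context learning with task diversity. arXiv:2410.21698.

P. W. Goldberg and M. R. Jerrum. 1995. Bounding the Vapnik-Chervonenkis dimension of concept classes parameterized by real numbers. *Machine Learning*, 18.

G. Heo, T. Ngotiaoco, K. Irie, S. J. Gershman, and B. L. Sabatini. 2026. Why depth matters in parallelizable sequence models: A Lie algebraic view. arXiv:2603.05573.

A. Kozachinskiy. 2024. Lower bounds on transformers with infinite precision. arXiv:2412.20195.

N. Limaye, S. Srinivasan, and S. Tavenas. 2021. Superpolynomial lower bounds against low-depth algebraic circuits. *FOCS*.

B. Liu, J. T. Ash, S. Goel, A. Krishnamurthy, and C. Zhang. 2023. Transformers learn shortcuts to automata. *ICLR*.

J. Liu, J. Grogan, O. Dugan, A. Rao, S. Arora, A. Rudra, and C. Ré. 2025. Towards learning high-precision least squares algorithms with sequence models. arXiv:2503.12295.

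W. Merrill, H. Jiang, Y. Li, A. Lin, and A. Sabharwal. 2026. Why are linear RNNs more parallelizable? arXiv:2603.03612.

W. Merrill, J. Petty, and A. Sabharwal. 2024. The illusion of state in state-space models. *ICML*.

W. Merrill and A. Sabharwal. 2023. The parallelism tradeoff: Limitations of log-precision transformers. *TACL*, 11.

K. Mulmuley. 1999. Lower bounds in a parallel model without bit operations. *SIAM J. Comput.*, 28(4).

D. Rolnick and M. Tegmark. 2018. The power of deeper networks for expressing natural functions. *ICLR*.

I. Safran and O. Shamir. 2017. Depth-width tradeoffs in approximating natural functions with neural networks. *ICML*.

M. Shakerinava, B. Khavari, S. Ravanbakhsh, and S. Chandar. 2026. The expressive limits of diagonal SSMs for state-tracking. arXiv:2603.01959.

M. Telgarsky. 2016. Benefits of depth in neural networks. *COLT*.

G. Vardi, D. Reichman, T. Pitassi, and O. Shamir. 2021. Size and depth separation in approximating benign functions with neural networks. *COLT*.

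Y. Yomdin and G. Comte. 2004. *Tame Geometry with Application in Smooth Analysis*. Springer.

## A Tame Activations

All the listed functions are Lipschitz, and ReLU is already piecewise polynomial.

Sigmoid, tanh, GELU, SiLU and softplus are within $2^{-P}$ of an affine function on each side of an interval $[-O(P),O(P)]$. Over that interval they extend analytically to the strip $|\operatorname{Im}z|\le1$, where they are bounded by $O(P)$. Split the interval into pieces of length $1/2$. By Cauchy's estimates, a Taylor polynomial of degree $O(P)$ has error at most $2^{-P}$ on each piece. The same argument treats $e^u$ for $u\le0$.

For $1/u$ and $u^{-1/2}$ on $[1,2^P+1]$, use the $O(P)$ intervals $[(3/2)^j,(3/2)^{j+1}]$. The Taylor series at the left endpoint converges with ratio at most $1/2$, so degree $O(P)$ suffices.

## B Rounding the Inputs

**Lemma 9.** *Let $\mathcal C$ be a deciding $(S,d,r)$-circuit. Draw $x$ from an $S$-smooth distribution, and draw $\tau$ uniformly within $\varepsilon\le1$ of $f(x)$. The probability that $|f(x)|\le S-1$ and that rounding $(x,\tau)$ to multiples of $2^{-p}$ changes the output is at most $S^{12rd}2^{-p}/\varepsilon$.*

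*Proof.* First suppose that $\tau$ is independent of $x$ and uniform on $[-S,S]$. Then the joint distribution is $S$-smooth. Round the coordinates one at a time. At each step, condition on all the other coordinates, which fixes a line.

By Lemma 1, the output can change only if the current coordinate is within $2^{-p}$ of one of at most $KS\Delta$ roots on that line. This has probability at most $2S\cdot KS\Delta\cdot2^{-p}$. There are at most $S$ coordinates.

On the event $|f(x)|\le S-1$, the actual law of $(x,\tau)$ has density at most $S/\varepsilon$ relative to this independent law. The probability in question is therefore at most
$$2S^4K\Delta\,2^{-p}/\varepsilon\le S^{12rd}2^{-p}/\varepsilon.\qquad∎$$
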